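# Topological Chern–Simons vortices are not determined by their zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the self-dual Chern–Simons–Higgs equation, and its rank two version, can have several topological solutions with the same vortex points. This settles the uniqueness problem for these equations in the negative. The number of solutions can be exponential in the vortex number $N$, on the plane and on every flat torus. Uniqueness was known for sufficiently separated vortices and for sufficiently clustered vortices. For the scalar equation we determine both thresholds asymptotically. The critical separation is $(8\pi N/\sqrt3)^{1/2}$. The critical cluster radius is $(N/\pi d_*)^{1/2}$, where $d_*$ is the supremum of the densities of periodic vortex condensates.

## 1. Introduction

With $u=\log|\phi|^2$, the self-dual Chern–Simons–Higgs model [HKP, JW] reduces to
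$$\Delta u+\varepsilon^{-2}e^u(1-e^u)=4\pi\sum_{p\in P}\delta_p. \tag{1.1}$$
Here $P$ lists the $N$ zeros of the Higgs field $\phi$, called vortices, with multiplicity. The rank two model with gauge group $U(1)^2$ reduces to
$$\begin{aligned}\Delta u_1+\varepsilon^{-2}e^{u_2}(1-e^{u_1})&=4\pi\sum_{p\in P_1}\delta_p,\\ \Delta u_2+\varepsilon^{-2}e^{u_1}(1-e^{u_2})&=4\pi\sum_{p\in P_2}\delta_p,\end{aligned} \tag{1.2}$$
where $P_i$ has $N_i\ge1$ points. Unless stated otherwise we rescale so that $\varepsilon=1$. A solution on the plane is *topological* if it tends to $0$ at infinity. A family of solutions on a fixed flat torus is topological if it tends to $0$ almost everywhere as $\varepsilon\to0$.

A basic problem is to describe the solutions with given zeros. Bubbling solutions depend delicately on the geometry, as Huang and Zhang [HZ] showed for (1.2); see [CLZ] for recent work. Topological solutions are the analogues of the Abelian Higgs vortices, which are determined by their zeros by Taubes's theorem [Tb]. The same property has been asserted for (1.1) in the physics literature (see [Le]), but it has remained an open problem (see [HL]).

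### Previous results

Planar topological solutions always exist, by Wang [Wa] and Spruck–Yang [SY] for (1.1), and by Lin–Ponce–Yang [LPY] for (1.2). Uniqueness was known in the following cases.

* All vortices coincide [CHMY, CCL].
* For (1.1), the distances between distinct vortices are all at least $C(N)$, or all at most $1/C(N)$, with an unspecified constant $C(N)$. This is due to Choe [Ch]; see [HL, Theorem B]. For (1.2) there are analogous results at small or large coupling [HLL, CC].
* On a torus, $\varepsilon$ is below a threshold depending on the vortices [Ch, Ta, HLL].

Huang and Lin [HL] asked whether the last threshold depends only on $N$, and gave a partial positive answer. To my knowledge, no example of non-uniqueness was known.

### New results

**Theorem 1 (non-uniqueness).** *Let $P_1,P_2$ consist of simple points, and let $P_1\cup P_2$ have at least two points. Suppose that distinct points of $P_1\cup P_2$ are at least $12$ apart, and that all lie in a closed disc of radius $\frac16\sqrt{N_1N_2}$. Then (1.2) has at least two topological solutions.*

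*In particular, (1.1) has at least two topological solutions for any $N\ge2$ points that are at least $12$ apart and lie in a disc of radius $N/6$.*

The $50\times50$ square array with spacing $12$ is an example, since $49\cdot6\sqrt2<2500/6$. As this inequality is strict, uniqueness fails on a nonempty open set of configurations.

**Theorem 2 (exponentially many solutions).** *For every $N$ there is a set $P$ of $N$ points for which (1.1) has at least $2^{\lfloor N/2500\rfloor}$ topological solutions on the plane. On every flat torus, (1.1) with vortices $\varepsilon P$ has at least as many topological families, distinct for all small $\varepsilon$.*

This answers the question of Huang and Lin in the negative. The next two theorems give the exact asymptotic extent of Choe's two uniqueness regimes, the first for simple zeros.

**Theorem 3 (sharp separation threshold).** *Put $L_N=(8\pi N/\sqrt3)^{1/2}$. Let $0<\eta<1$ and $N\ge N_0(\eta)$.*

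*(a) If $N$ points have mutual distances at least $(1+\eta)L_N$, then (1.1) has exactly one topological solution.*

*(b) There are $N$ points with mutual distances at least $(1-\eta)L_N$ for which it has at least two.*

Let $d_*$ be the supremum of $N/|\Omega|$ over all flat tori $\Omega$ and all $N$-point configurations for which (1.1) with $\varepsilon=1$ is solvable on $\Omega$. This is the solvability threshold of Caffarelli and Yang [CY], optimized over tori and configurations. Integrating the equation gives $d_*\le1/(16\pi)$, and we shall see that $d_*\ge1/(72\sqrt3)$.

**Theorem 4 (sharp clustering threshold).** *Put $\rho_N=(N/\pi d_*)^{1/2}$, so that $4\sqrt N\le\rho_N\le6.31\sqrt N$. Let $0<\eta<1$ and $N\ge N_0(\eta)$. Multiple zeros are allowed.*

*(a) If $N$ vortices lie in a disc of radius $(1-\eta)\rho_N$, then (1.1) has exactly one topological solution.*

*(b) There are $N$ vortices in a disc of radius $(1+\eta)\rho_N$ for which it has at least two.*

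For the system, uniqueness fails even when each field vanishes at only one point, as in the main equation of [HZ].

**Theorem 5.** *Consider (1.2) on the plane with right-hand sides $4\pi N\delta_{p_1}$ and $4\pi N\delta_{p_2}$. Let $0<\eta<1$ and $N\ge N_0(\eta)$. The topological solution is unique if $|p_1-p_2|\le(4-\eta)\sqrt N$. It is not unique if $(4+\eta)\sqrt N\le|p_1-p_2|\le N/3$.*

The least $N$ for which uniqueness fails, and the exact value of $d_*$, are not determined here.

### The mechanism

The flux density $e^u(1-e^u)$ vanishes both at $u=0$ and at $u=-\infty$. In a *dilute* solution, each vortex carries its own flux. In a *droplet*, $u$ is very negative on a large region, and the flux sits in a wall of length about $4\pi N$ around it. A droplet has radius of order $N$, while a dilute configuration fits in a disc of radius of order $\sqrt N$. So the same zeros can support both.

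The wall profile appears in [JLW], and the droplet picture of a radial vortex in [BG]. The formal limit is a Bernoulli free boundary problem, where barriers and non-uniqueness go back to Beurling and Henrot (see [He]). These works serve only as motivation. Beyond standard analysis we use two published results, both stated in Section 4.

## 2. Barriers

Put $w_i=-u_i$ and
$$\mu_P=4\pi\sum_{p\in P}\delta_p,\qquad g(a,b)=e^{-b}(1-e^{-a}),\qquad f(a)=g(a,a).$$
Then (1.1) becomes $-\Delta w+f(w)=\mu_P$, and (1.2) becomes
$$-\Delta w_1+g(w_1,w_2)=\mu_{P_1},\qquad-\Delta w_2+g(w_2,w_1)=\mu_{P_2}. \tag{2.1}$$
Topological solutions, and all solutions on tori, are positive by the maximum principle. If $P_1=P_2$, then $\Delta(w_1-w_2)=e^{-w_2}-e^{-w_1}$ has the sign of $w_1-w_2$, so such solutions have $w_1=w_2$. Statements about (2.1) therefore include the scalar case.

For $a,b\ge0$ we have
$$0\le g\le1,\quad 0\le\partial_ag\le1,\quad\partial_bg\le0,\quad f\le\tfrac14,\quad|f'|\le1 .$$
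Since $\Delta w_i\le1$, every positive solution satisfies
$$\frac1\pi\int_{B_1(z)}w_i\le w_i(z)+\frac18. \tag{2.2}$$

A *pole* of multiplicity $m$ is a point $p$ near which $w+2m\log|x-p|$ extends continuously; we set $w(p)=+\infty$. A *supersolution* is a nonnegative pair, continuous apart from a discrete set of poles, that satisfies (2.1) with $\ge$ in the sense of distributions. It may have more poles than $P_1,P_2$. A *subsolution* is defined with $\le$, and on the plane it must have compact support. Its poles lie among the vortices. Inequalities between pairs are componentwise.

We have $g(\log2+a,\log2+b)\ge\frac14e^{-b}$ for $a,b\geq0$. Hence $\log2+\Phi$ is a supersolution whenever $\Phi\ge0$ and
$$\Delta\Phi_1+\mu_{P_1}\le\tfrac14e^{-\Phi_2},\qquad\Delta\Phi_2+\mu_{P_2}\le\tfrac14e^{-\Phi_1}. \tag{2.3}$$

Identify $\mathbb R^2$ with $\mathbb C$. For $P\subset\overline B_\rho$ and $R>\rho$, let
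$$G_R[P](z)=\sum_{p\in P}\log\left|\frac{R^2-\bar pz}{R(z-p)}\right|^2$$
be the Green potential of $\mu_P$ in $B_R$, extended by zero. Since $\log y\ge1-1/y$, each term is at least $(R^2-|z|^2)(R^2-|p|^2)/|R^2-\bar pz|^2$. So if $P$ has $N$ points,
$$G_R[P]\ge N\,\frac{R-\rho}{R+\rho}\Big(1-\frac{|z|^2}{R^2}\Big)\quad\text{in }B_R. \tag{2.4}$$

The first lemma is Serrin's sweeping principle.

**Lemma 2.1.** *For $s$ in an interval, let $W^s$ be a supersolution and $w^s\geq0$ a solution of (2.1) with $g$ replaced by $\lambda_s^2g$. Suppose they have the same poles, which may depend on $s$. Suppose $\xi^s=W^s-w^s$ is continuous in $(s,x)$, and is positive outside a compact set, locally uniformly in $s$. If $\xi^s>0$ everywhere for one $s$, then this holds for all $s$.*

*Proof.* The set of such $s$ is open. If $\xi^s\ge0$, the bounds on the derivatives of $g$ give $-\Delta\xi^s_i+\lambda_s^2\xi^s_i\ge0$. By the strong maximum principle, the set is also closed. ∎

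**Lemma 2.2.** *Let $P_1,P_2\subset\overline B_\rho$ and $N=\max(N_1,N_2)$. There is an absolute constant $C_0$ with the following property. For each $S\ge C_0N(1+\rho)$ there is a supersolution $\log2+\Phi^S$, with $\Phi^S\ge0$ supported in $B_{2S}$, that lies above every topological solution. Any given subsolution lies below it for large $S$.*

*Proof.* Fix a smooth $\varphi_0\ge0$ on $\mathbb C\setminus\{0\}$ that equals $-2\log|z|$ for $|z|\le\frac12$ and vanishes for $|z|\ge1$. Put
$$\Phi_i^S(z)=\frac1N\sum_{p\in P_i}\varphi_0\Big(\big((z-p)/S\big)^N\Big).$$
Then $\Delta\Phi_i^S+\mu_{P_i}$ is a function bounded by $CN^2/S^2$. On its support, $|z-p|\ge2^{-1/N}S$ for some vortex $p$. For every vortex $q$ we then have $|(z-q)/S|^N\ge\frac12(1-4\rho/S)^N\ge\frac14$. So $\Phi_1^S,\Phi_2^S\le C$ on that support, and (2.3) holds if $C_0$ is large.

On a fixed compact set, $\Phi_i^S=2\sum_{p\in P_i}\log(S/|z-p|)$ for large $S$. Hence any subsolution or topological solution lies strictly below $\log2+\Phi^S$ for large $S$. For solutions, Lemma 2.1 extends this to all admissible $S$. ∎

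**Lemma 2.3.** *Let $\underline w$ be a subsolution. On the plane there is a topological solution $w\ge\underline w$ that lies below every supersolution $\overline w\ge\underline w$. On a torus there is a solution between $\underline w$ and any supersolution $\overline w\ge\underline w$.*

*Proof.* The function $a-g(a,b)$ is nonnegative and nondecreasing in $a,b\ge0$. So the map
$$(\mathcal Tw)_i=(1-\Delta)^{-1}\big(\mu_{P_i}+w_i-g(w_i,w_{3-i})\big)$$
preserves order. By the maximum principle, $\mathcal T\underline w\ge\underline w$ and $\mathcal T\overline w\le\overline w$. The iterates $\mathcal T^n\underline w$ thus increase to a solution that lies below every supersolution $\overline w\ge\underline w$, provided one exists.

On the plane, Lemma 2.2 supplies such a supersolution and shows that $w$ is bounded outside a disc. There $\Delta w_i\ge c^2w_i$ for some $c>0$. Comparison with $Ce^{-c|x|}+\epsilon(\cosh cx_1+\cosh cx_2)$, with $\epsilon\downarrow0$, gives exponential decay. ∎

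Taking $\underline w=0$ gives the *least* topological solution, which lies below every supersolution. Consequently:

$$\text{uniqueness fails if some subsolution exceeds some supersolution at one point.} \tag{2.5}$$

It is enough that this happens in one component.

## 3. Proofs of Theorems 1 and 2

**Lemma 3.1 (dilute supersolution).** *Suppose $P_1,P_2$ consist of simple points, and distinct points of $P_1\cup P_2$ are at least $12$ apart. Then there is a supersolution $\log2+\Phi$ with $\Phi=0$ outside the discs $B_6(p)$, $p\in P_1\cup P_2$.*

*Proof.* With $t=|x|^2/36$, put $\varphi=-\log t+(t^2-1)/2$ for $t\le1$, and $\varphi=0$ otherwise. This function is nonnegative and is $C^1$ away from $0$. In $B_6$,
$$\Delta\varphi+4\pi\delta_0=\tfrac29t\le\tfrac14e^{-\varphi}.$$
Let $\Phi_i=\sum_{p\in P_i}\varphi(\cdot-p)$. The discs $B_6(p)$ are disjoint, and on each of them $\Phi_i$ is either $\varphi(\cdot-p)$ or $0$. So (2.3) holds. ∎

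The construction also applies to the hexagonal lattice with spacing $12$. With Lemma 2.3 it gives $d_*\ge1/(72\sqrt3)$.

**Lemma 3.2 (droplet subsolution).** *Let $M=\sqrt{N_1N_2}$ and $P_1,P_2\subset\overline B_{M/6}$, with any multiplicities. Then there is a subsolution with $\underline w_i\ge2N_i/9$ on $\overline B_{M/6}$.*

*Proof.* Put $R=M/2$, $t=|x|^2/R^2$ and $b_i=N_i/4$, so that $R^2=4b_1b_2$. By (2.4), $G_R[P_i]\ge2b_i(1-t)$.

For $\{i,j\}=\{1,2\}$, let $\psi_i$ solve $-\Delta\psi_i=e^{-b_j(1-t)}$ in $B_R$ with zero boundary values. On radial functions, $\Delta=4R^{-2}\partial_t\,t\,\partial_t$. Hence
$$-\partial_t\psi_i=\frac{R^2}{4t}\int_0^te^{-b_j(1-s)}ds\le\frac{R^2}4\int_0^1e^{-b_j(1-s)}ds\le\frac{R^2}{4b_j}=b_i .$$
Therefore $\underline w_i:=G_R[P_i]-\psi_i\ge b_i(1-t)$. In $B_R$ it follows that
$$-\Delta\underline w_i+g(\underline w_i,\underline w_j)\le\mu_{P_i}-e^{-b_j(1-t)}+e^{-\underline w_j}\le\mu_{P_i}.$$
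Since $\underline w_i\ge0$ vanishes on $\partial B_R$, extending it by zero adds a nonnegative measure to its Laplacian. So the extension is a subsolution. Finally, $t\le1/9$ on $\overline B_{M/6}$. ∎

**Proof of Theorem 1.** Centre the disc at $0$. It contains two points at least $12$ apart, so $\max N_i\ge M\ge36$. Being connected, it is not covered by the disjoint open discs $B_6(p)$. At an uncovered point, the supersolution of Lemma 3.1 equals $\log2$, while one component of the subsolution of Lemma 3.2 is at least $8$. Now apply (2.5). ∎

**Proof of Theorem 2.** For the $50\times50$ array we have two ordered pairs of barriers:

* zero, and the supersolution of Lemma 3.1;
* the subsolution of Lemma 3.2, and a supersolution above it from Lemma 2.2.

Both supersolutions equal $\log2$ plus a compactly supported function.

Let $P$ consist of $k=\lfloor N/2500\rfloor$ copies of the array and $N-2500k$ single points. For the single points use the first type of pair. Place the pieces so far apart that the supports belonging to different pieces are disjoint. Choose either pair for each array, and add the compactly supported parts. This gives $2^k$ ordered pairs of barriers for $P$. The resulting solutions are distinct: at the centre of each array, $w\le\log2$ for the first choice and $w\ge8$ for the second.

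Let $\Omega$ be a flat torus. All the supports lie in a fixed disc $B$, which embeds in $\varepsilon^{-1}\Omega$ for small $\varepsilon$. The same barriers give $2^k$ distinct solutions $w$ on $\varepsilon^{-1}\Omega$. Outside $B$ they are subharmonic and at most $\log2$, so $w\le4f(w)$ there. Also $\int f(w)=4\pi N$. By the mean value inequality, $u_\varepsilon(x)=-w(x/\varepsilon)$ is $O(\varepsilon^2)$ on compact subsets of $\Omega\setminus\{0\}$. So these families are topological. ∎

## 4. Proof of Theorem 3

### Part (b)

Put $\theta=1-\eta$. Let $P$ consist of the $N$ points nearest to $0$ in the hexagonal lattice with spacing $\theta L_N$. The lattice has area $4\pi\theta^2N$ per point. So $P\subset\overline B_\rho$ with $\rho=(2\theta+o(1))N$, and $P/N$ becomes equidistributed in $B_{2\theta}$.

Put $R=(1+\theta)N$, $t=|x|^2/R^2$ and $G=G_R[P]$. By (2.4), $G\ge cN(1-t)$, with $c>0$ independent of $N$. On the inner side of the circle $|y|=1+\theta$, near that circle,
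$$N^{-1}G(Ny)\to2\log\frac{1+\theta}{|y|}\quad\text{in }C^1 .$$
Since $2/(1+\theta)>1$, there are constants $\kappa>1$ and $\gamma>0$ such that, for large $N$, $|\nabla G|\ge\kappa$ where $1-\gamma\le t\le1$.

In $B_R$ define
$$h=G-(1-t)+\log(\kappa-1),\qquad\underline w=\log\frac{1+e^h}{\kappa}.$$
For large $N$, $\underline w$ is nonnegative, vanishes on $\partial B_R$, and has poles $P$. Away from $P$,
$$\Delta\underline w=\frac{e^h}{(1+e^h)^2}\Big(|\nabla h|^2+\frac{4(1+e^h)}{R^2}\Big),\qquad f(\underline w)\le\frac{\kappa e^h}{(1+e^h)^2}.$$
The bracket is at least $\kappa$ for large $N$. Indeed, $|\nabla h|\ge\kappa-2/R$ where $t\ge1-\gamma$, and $h\ge c\gamma N-C$ elsewhere. So $\underline w$, extended by zero, is a subsolution.

At the midpoint of two neighbouring vortices, $\underline w\to\infty$ as $N\to\infty$, while the supersolution of Lemma 3.1 equals $\log2$. Now apply (2.5). ∎

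### Part (a)

We use two known results.

* **Groemer–Oler inequality** [Gr, Ol]. A compact convex set of area $A$ and perimeter $\ell$ contains at most $\frac{2A}{\sqrt3L^2}+\frac{\ell}{2L}+1$ points with mutual distances at least $L$.
* **One vortex** ([Ch]; see [HL, Theorem B]). For $P=\{0\}$ the topological solution $w_0$ is unique, and $-\Delta+f'(w_0)$ has trivial kernel in $H^2(\mathbb R^2)$.

Put $\theta=1+\eta$ and $L=\theta L_N$. Constants below depend only on $\theta$. Since $\int_0^\infty f=\frac12$, we can fix $0<\tau<\frac12<\tau'$ with $\int_\tau^{\tau'}f>1/(2\theta)$.

Let $w$ be a topological solution and $U$ a component of $\{w>\tau\}$. Then $U$ is bounded. It contains $n\ge1$ vortices, because $w$ is subharmonic away from $P$. We show first that $n=1$ and that $U$ has bounded diameter.

**Step 1: a short level curve.** For $s>\tau$ let $U_s=U\cap\{w>s\}$, so that $\overline{U_s}\subset U$. Put
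$$m(s)=4\pi n-\int_{U_s}f(w).$$
This function is nondecreasing. Almost every $s$ is a regular value of $w$, and for such $s$,
$$m(s)=\int_{\partial U_s}|\nabla w|,\qquad m'(s)=f(s)\int_{\partial U_s}|\nabla w|^{-1}.$$
In particular $m\ge0$, so
$$\int_Uf(w)\le4\pi n. \tag{4.1}$$
Let $\ell(s)$ be the length of $\partial U_s$. By Cauchy–Schwarz, $f\ell^2\le mm'$, and so $\int_\tau^{\tau'}f\ell^2\le8\pi^2n^2$. We may therefore fix a regular value $s\in(\tau,\tau')$ with
$$\ell(s)^2\le16\pi^2\theta n^2. \tag{4.2}$$

**Step 2: local flux.** *If $x\in U$, $w(x)\le\tau'$ and $\operatorname{dist}(x,P)\ge2$, then $\int_{U\cap B_2(x)}f(w)\ge c$.*

Since $0\le f(w)/w\le1$, Harnack's inequality and gradient estimates give $C^{-1}\le w\le C$ and $|\nabla w|\le C$ on $B_{3/2}(x)$. So $\Delta w=f(w)\ge4c_1>0$ there. The function $w(y)-c_1|y-x|^2$ is subharmonic in $U\cap B_1(x)$. It exceeds $\tau$ at $x$ and is at most $\tau$ on $\partial U$. Hence $w(y)\ge\tau+c_1$ for some $y\in U\cap\partial B_1(x)$. By the gradient bound, $U$ contains a disc of fixed radius about $y$. This proves the claim.

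**Step 3: counting vortices.** The components of $\partial U_s$ are disjoint Jordan curves. Among the Jordan domains they bound, let $V_1,V_2,\dots$ be the maximal ones. These are disjoint and cover $U_s$, so they contain all $n$ vortices of $U$. Their perimeters satisfy $\sum\ell_j\le\ell(s)$.

Let $p\in P\cap U\cap V_j$, and suppose $U\not\subset B_b(p)$ for some $b\le L/2$. For $\ell_j<r<b$, the circle $\partial B_r(p)$ meets $U$, since $U$ is connected. The circle is not contained in $U_s$. Otherwise it would lie in some $V_i$, which would then contain $B_r(p)\supset\overline{V_j}$, contrary to maximality. As $\partial U_s\subset U$, the circle therefore meets $U\setminus U_s$. Applying Step 2 at the radii $\ell_j+2,\ell_j+6,\dots$ gives
$$\int_{U\cap B_b(p)}f(w)\ge c\,(b-\ell_j-4). \tag{4.3}$$

Suppose $n\ge2$. Then (4.3) applies with $b=L/2$, and the discs $B_{L/2}(p)$ are disjoint. By (4.1), at most $Cn/L$ vortices of $U$ lie in domains with $\ell_j\le L/4$.

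The convex hull of any other $V_j$ has perimeter at most $\ell_j$, and so has area at most $\ell_j^2/4\pi$. By the Groemer–Oler inequality it contains at most
$$\frac{\ell_j^2}{2\sqrt3\,\pi L^2}+\frac{5\ell_j}{L}$$
vortices. Summing and using (4.2), we obtain
$$n\le\frac{8\pi\theta n^2}{\sqrt3L^2}+\frac{Cn}L=\frac{n^2}{\theta N}+\frac{Cn}L\le\Big(\frac1\theta+\frac CL\Big)n .$$
This is false for large $N$.

Hence $n=1$. Now (4.1)–(4.3) give $U\subset B_{C_1}(p)$ for a constant $C_1$. So every topological solution satisfies
$$w\le\tau\quad\text{outside }\bigcup_{p\in P}B_{C_1}(p). \tag{4.4}$$

**Step 4: uniqueness.** Suppose that, along a sequence $N\to\infty$, there is a topological solution $\tilde w$ other than the least one $w$. Put $\xi=(\tilde w-w)/\max(\tilde w-w)$. Then $\Delta\xi=q\xi$, where
$$q=\int_0^1f'\big(w+a(\tilde w-w)\big)\,da .$$
We have $|q|\le1$, and $q\ge f'(\tau)>0$ outside the discs in (4.4). So $\xi$ attains its maximum within distance $C_1$ of a vortex, which we translate to $0$.

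By (4.4) and elliptic estimates, the functions $w+2\log|x|$, $\tilde w+2\log|x|$ and $\xi$ converge locally along a subsequence. The limits of $w$ and $\tilde w$ solve the one-vortex equation and are bounded outside a disc. They are therefore topological, as in Lemma 2.3, and both equal $w_0$. The limit of $\xi$ is a bounded nonzero solution of $\Delta\xi=f'(w_0)\xi$. It decays exponentially, because $f'(w_0)\to1$ at infinity. This contradicts the one-vortex result. ∎

## 5. A droplet is the greatest solution

In Sections 5–7 we fix $A>0$, take $N_1=N_2=N$, and write
$$\rho=A\sqrt N,\qquad T=(\log N)^2,\qquad R=T^2\sqrt N .$$
Note that $e^{-T}$ tends to zero faster than any power of $N$.

**Proposition 5.1.** *Let $N\ge N_0(A)$ and $P_1,P_2\subset\overline B_\rho$. Suppose a topological solution satisfies $w_1,w_2\ge T$ on $B_R$. Then every topological solution $\tilde w$ satisfies $\tilde w\le w$.*

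*Proof.* We compare $w$ with dilations of $\tilde w$. A dilation moves the poles, and we correct for this inside $B_R$.

**The barrier.** For $0\le s<1$ put
$$\lambda=(1-s)^{-1}\ge e^s,\qquad P_i^s=(1-s)P_i,\qquad G_i^s=G_R[P_i^s].$$
On the plane, $-\Delta G_i^s=\mu_{P_i^s}-\beta_i^s$, where $\beta_i^s$ is the measure on $\partial B_R$ with density
$$2\sum_{q\in P_i^s}\frac{R^2-|q|^2}{R|z-q|^2}.$$
The logarithmic derivative in $s$ of each term is $O(\rho/R)=O(T^{-2})$. So with $\alpha=1/(2T)$ and $N$ large,
$$\beta_i^s\le(1+\alpha s)\beta_i^0. \tag{5.1}$$

Let $v_i=w_i-G_i^0$. This function is continuous and equals $w_i$ outside $B_R$. In $B_R$ we have $\Delta v_i\le e^{-T}$, so $v_i\ge T-R^2e^{-T}/4\ge T-1$ there.

By Lemma 2.2, $w_i\le\log2$ outside $B_{N^2}$. Fix a smooth $\chi_0$ with $\frac14\le\chi_0\le\frac12$ that is constant near infinity and equals $\frac12-|x|^2/8$ on $B_1$. Put $\chi(x)=\chi_0(x/N^2)$. Then $\Delta\chi=-\frac12N^{-4}$ in $B_{N^2}$, and $|\Delta\chi|\le CN^{-4}$ everywhere. Define
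$$W_i^s=G_i^s+(1+\alpha s)v_i+s\chi .$$
Thus $W^0=w$ and $W_i^s\ge G_i^s+s/4$.

We claim that $W^s$ is a supersolution for the vortices $P_i^s$ and the nonlinearity $\lambda^2g$. We have $-\Delta v_1=\beta_1^0-g(w_1,w_2)$. By (5.1) and symmetry, it suffices to prove
$$\lambda^2g(W_1^s,W_2^s)-(1+\alpha s)\,g(w_1,w_2)\ge s\Delta\chi. \tag{5.2}$$

**Points where $w_2<T$.** These lie outside $B_R$, so $W_2^s\le w_2+s$ and $W_1^s\ge w_1+s/4$. Hence
$$\lambda^2g(W_1^s,W_2^s)\ge e^se^{-w_2}(1-e^{-w_1-s/4}).$$
The left side of (5.2) is therefore at least $e^{-w_1-w_2}(1-e^{-s/4})$. This is nonnegative, which suffices in $B_{N^2}$. Outside $B_{N^2}$ it is at least $s/32$, which suffices for large $N$.

**Points where $w_2\ge T$.** These lie in $B_{N^2}$, and there $v_2\ge T-1$ and $v_1\ge0$. Outside $B_R$ we have $e^{-G_i^s}=1$. Inside, $e^{-G_i^s}$ is a product of $N$ factors in $[0,1]$, each with $s$-derivative $O(\rho/R)$. So
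$$e^{-W_i^s}\le e^{-v_i},\qquad|\partial_se^{-W_i^s}|\le C(N+v_i)e^{-v_i}.$$
It follows that $|\partial_sg(W_1^s,W_2^s)|\le CNe^{-T}$. Also $g(w_1,w_2)\le e^{-T}$ and $\lambda\geq1$. So the left side of (5.2) is at least $-CsNe^{-T}\ge-\frac12sN^{-4}$. This proves the claim.

**Sweeping.** The pair $\tilde w^s(x)=\tilde w(\lambda x)$ solves the system with vortices $P_i^s$ and nonlinearity $\lambda^2g$. Choose $S>\rho$ with $\tilde w_i\le\frac18$ outside $B_S$. By the maximum principle, $\tilde w_i\le G_S[P_i]+\frac18$. For $s$ close to $1$ this gives
$$\tilde w_i^s\le G_{S/\lambda}[P_i^s]+\tfrac18\le G_i^s+\tfrac18<W_i^s .$$
By Lemma 2.1, $\tilde w^s<W^s$ for all $s\in(0,1)$. Let $s\to0$. ∎

## 6. Proof of Theorem 4

### Part (b)

Choose a solution on a torus with vortex density $d>d_*/(1+\eta)^2$, and lift it to a periodic function $\overline w$ on the plane. Let $P$ consist of its $N$ poles nearest to $0$, counted with multiplicity. They lie in a disc of radius $(1+o(1))(N/\pi d)^{1/2}$. For large $N$ this is less than both $(1+\eta)\rho_N$ and $N/6$.

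The function $\overline w$ is a supersolution for $P$. At a fixed point that is not a pole, the subsolution of Lemma 3.2 exceeds $\overline w$ for large $N$. Now apply (2.5). ∎

### Part (a)

We show that a solution which is not a droplet can be cut up and reassembled into a periodic supersolution of almost the same density.

**Proposition 6.1.** *Suppose that for a sequence $N\to\infty$ there are configurations $P\subset\overline B_\rho$ and scalar topological solutions $w$ with $\inf_{B_R}w<T$. Then $d_*\ge1/(\pi A^2)$.*

This implies (a). Indeed, take $A=(1-\eta)(\pi d_*)^{-1/2}$. For large $N$, every topological solution must then satisfy $w\ge T$ on $B_R$. By Proposition 5.1, any two coincide.

*Proof.* Put $D=T^6$ and $K=D^3$. Let $E=\{w\le T\}$. For $p\in P$ let $d(p)=\operatorname{dist}(p,E)$, so that $d(p)\le2R$. Call $p$ *good* if $d(p)\le D$, and *bad* otherwise.

**Step 1: there are $o(N)$ bad vortices.** Let $p$ be bad and put $d=d(p)$. Let $n$ be the number of vortices in $\overline B_{d/2}(p)$. In $B_d(p)$ we have $f(w)\le e^{-T}$. The maximum principle and (2.4) give
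$$w\ge\Big(\frac n3-\frac{e^{-T}d^2}4\Big)\Big(1-\frac{|x-p|^2}{d^2}\Big)\quad\text{in }B_d(p).$$
Choose $z\in E\cap\partial B_d(p)$. The disc $B_1(z)$ contains a disc of radius $\frac14$ on which the last factor is at least $1/(2d)$. By (2.2),
$$n\le C(e^{-T}d^2+Td)\le C(e^{-T}+T/D)\,d^2 .$$
By Vitali's lemma, we can select disjoint discs $B_{d(p)/6}(p)$, with $p$ bad, whose triples cover all bad vortices. The selected discs lie in $B_{2R}$. So the number of bad vortices is at most
$$C(e^{-T}+T/D)R^2=O(N/T).$$

**Step 2: for good $p$, the component of $\{w>K\}$ containing $p$ has diameter at most $6D$.** Choose $z\in E$ with $|z-p|\le D$. In $B=B_{4D}(z)$ write
$$w=\sum_{q\in P\cap B}G_q+h-\psi .$$
Here $G_q$ and $\psi$ are the Green potentials in $B$ of $4\pi\delta_q$ and of $f(w)$, and $h$ is harmonic. We have $h\ge0$ and $0\le\psi\le D^2$. Hence
$$\sum G_q(z)+h(z)\le T+D^2 .$$
By Harnack's inequality, $h\le CD^2$ on $B_{3D}(z)$. Moreover,
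$$\frac1D\int_{2D}^{3D}\max_{\partial B_r(z)}G_q\,dr\le C\,G_q(z).$$
For $|q-z|\ge\frac72D$ this is again Harnack's inequality. For the other $q$ it follows from $G_q(z)\ge2\log\frac87$ and
$$\max_{\partial B_r(z)}G_q\le2\log\frac{8D}{\big|r-|q-z|\big|}.$$
Summing over $q$, we find $r\in(2D,3D)$ with $w\le CD^2<K$ on $\partial B_r(z)$. This circle encloses $p$, which proves Step 2.

**Step 3: gluing.** Fix $\gamma\in(0,1)$ and put $W(x)=w(e^{-\gamma}x)+2\gamma$. Since $f(a+2\gamma)\ge e^{-2\gamma}f(a)$, this is a supersolution with poles $e^\gamma P$. Also $W>2\gamma$.

Let $\zeta$ solve $\zeta''=f(\zeta)$ with $\zeta(0)=\gamma$ and $\zeta'(0)=0$. It is even and convex, and $\zeta(t)\ge c_\gamma|t|$. Let $\Gamma$ be a square grid of lines with mesh $\ell=N^{1/4}$, and put
$$Z(x)=\zeta(\operatorname{dist}(x,\Gamma)).$$
Locally $Z$ is a minimum of finitely many solutions of $\Delta Z=f(Z)$. A minimum of supersolutions is a supersolution, by Kato's inequality. So $Z$ is a supersolution without poles.

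Call $e^\gamma p$ *retained* if $p$ is good and $\operatorname{dist}(e^\gamma p,\Gamma)\ge K^2$. Since $K^2/\ell\to0$, averaging over translations of $\Gamma$ shows that we can retain $N-o(N)$ poles. Let $O$ be the union of the components of $\{W>K+2\gamma\}$ that contain retained poles. By Step 2, for large $N$,
$$Z\ge c_\gamma(K^2-6e^\gamma D)>K+2\gamma=W\quad\text{on }\partial O .$$

Define $Y=W$ in $O$ and $Y=\min(W,Z)$ outside $O$. The two formulas agree near $\partial O$. Near each pole of $W$ outside $O$ we have $Y=Z$. So $Y$ is a supersolution for the $N-o(N)$ poles in $O$. Finally, $Y=Z$ near $\Gamma$, because $Z<2\gamma<W$ there.

Take the grid squares that meet $\overline B_{e^\gamma\rho}$. Translate them by grid vectors to form a single row, and identify opposite sides of this rectangle. Since $Z$ is periodic, the pieces of $Y$ fit together to form a supersolution on the resulting torus. The torus carries $N-o(N)$ poles, and its area is at most
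$$\pi(e^\gamma\rho+2\ell)^2=(1+o(1))\,\pi e^{2\gamma}A^2N .$$
By Lemma 2.3 with $\underline w=0$, it has a solution with these poles. Hence $d_*\ge e^{-2\gamma}/(\pi A^2)$. Let $\gamma\to0$. ∎

## 7. Proof of Theorem 5

Place the midpoint of $p_1$ and $p_2$ at $0$.

**Non-uniqueness.** Let $a=2+\eta/2$. Since $\pi a^2>4\pi$, there is a continuous radial function $\sigma\geq0$, positive exactly on $B_a$, with $\int\sigma=4\pi$ and $\max\sigma<e^{-\gamma}$ for some $\gamma>0$. Let $\varphi$ be the radial solution of $-\Delta\varphi=4\pi\delta_0-\sigma$ that vanishes outside $B_a$. It is positive in $B_a$. Put
$$\overline w_i=\gamma+N\varphi\big((x-p_i)/\sqrt N\big).$$
The discs $B_{a\sqrt N}(p_i)$ are disjoint. So $\overline w$ is a supersolution provided
$$\sigma\le e^{-\gamma}(1-e^{-\gamma-N\varphi}).$$
This holds where $\sigma\le f(\gamma)$. Elsewhere $\varphi$ has a positive lower bound, so it holds for large $N$.

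We have $\overline w_i(0)=\gamma$, while Lemma 3.2 gives a subsolution with $\underline w_i(0)\ge2N/9$. Now apply (2.5).

**Uniqueness.** Let $w$ be any topological solution. By Proposition 5.1 with $A=2$, it suffices to show that $w_1,w_2\ge T$ on $B_R$.

We have $-\Delta w_i\ge4\pi N\delta_{p_i}-1$. The maximum principle in $B_{2\sqrt N}(p_i)$ gives
$$w_i\ge N(t-1-\log t),\qquad t=|x-p_i|^2/(4N)\le1 .$$
Hence $w_1,w_2\ge cN$ on $\overline B_r$, where $r=\eta\sqrt N/4$ and $c=c(\eta)>0$.

Let $B_d$ be the largest disc about $0$ on which both components exceed $T$. Then $d>r$. Suppose $d\le R$. By symmetry we may assume that $w_1(z)=T$ for some $z\in\partial B_d$. In $B_d$ we have $\Delta w_1\le e^{-T}$, so comparison on $B_d\setminus\overline B_r$ gives
$$w_1\ge cN\min\Big\{1,\frac{\log(d/|x|)}{\log(d/r)}\Big\}-1\quad\text{in }B_d .$$
On a disc of radius $\frac14$ inside $B_1(z)$, the right side is at least $cN/(2R\log N)-1$. This is of order $\sqrt N/(\log N)^5$, which contradicts (2.2) for large $N$. So $d>R$, as required. ∎
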